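\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{fact}[sat]{Fact}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}   \newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}   \newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\CD}{\mathcal D}  \newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}  \newcommand{\CX}{\mathcal X}
\newcommand{\D}{\partial}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Nov}{Nov}

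\begin{document}

\title[]{Expanding hyperbolic manifolds with bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\ge4$ there are infinitely many closed hyperbolic $n$-manifolds with bounded rank whose injectivity radius and first eigenvalue of the Laplacian are bounded below. The finiteness theorem of Biringer and Souto therefore fails in all dimensions above three. Examples occur among the covers of every closed arithmetic manifold of simplest type.

\vspace{3mm}

\noindent \scriptsize{MATHEMATICS SUBJECT CLASSIFICATION:} \small 57M50, 20F65, 22E40
\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a group, the smallest size of a generating set, is among the simplest measures of the complexity of a closed hyperbolic manifold and among the hardest to relate to its geometry. It does not bound the volume, as the cyclic covers of a fibered $3$-manifold show. Those covers are long and thin, however, and Biringer and Souto \cite{BS} proved that in dimension $3$ something of the kind is forced: only finitely many closed hyperbolic $3$-manifolds satisfy
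\begin{equation}\label{eq:three}
\inj(M)\ge\epsilon,\qquad \lambda_1(M)\ge\delta,\qquad \rank(\pi_1M)\le k
\end{equation}
for given $\epsilon,\delta,k>0$. Later they showed that a thick $3$-manifold of bounded rank is coarsely a metric graph with boundedly many edges \cite{BS-thick}, and Zevenbergen \cite{Zev} has recently removed the bound on injectivity radius from their results on arithmetic $3$-manifolds.

The conditions \eqref{eq:three} make sense in any dimension, while the proof in \cite{BS} rests on tameness and on the Thurston--Canary covering theorem. The purpose of this paper is to decide whether the theorem itself is special to dimension $3$. It is.

\begin{sat}\label{thm:main}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, where $n\ge4$. There are $k,\delta>0$ and a tower of finite covers $\cdots\to M_2\to M_1\to M$ with $\vol(M_i)\to\infty$ such that
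$$\rank(\pi_1M_i)\le k\quad\text{and}\quad\lambda_1(M_i)\ge\delta\quad\text{for all }i.$$
\end{sat}

Since $\inj(M_i)\ge\inj(M)$, these covers satisfy all of \eqref{eq:three}. Here, \emph{simplest type} means that $M$ comes from a quadratic form over a totally real number field. Such manifolds exist in every dimension, and when $n$ is even every arithmetic manifold is of this type. We do not treat the other closed hyperbolic manifolds.

Closed hyperbolic manifolds with bounded rank and unbounded volume were known to exist in every dimension. Kielak's theorem \cite{Kielak} applies to the fundamental groups of the manifolds above, by \cite{BHW}, and gives a finite index subgroup that maps onto $\BZ$ with finitely generated kernel; see \cite{JNW,IMM} for explicit fiberings of this kind. But the resulting cyclic covers have $\lambda_1\to0$, as does any tower pulled back from an amenable quotient. Expanding towers of bounded rank do exist in some word hyperbolic groups: one applies the Rips construction \cite{Rips} to $\SL_3\BZ$ and pulls back the $3$-generator finite index subgroups of \cite{SV}. Those groups are built for the purpose, whereas in Theorem \ref{thm:main} the group is given.

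The proof of Theorem \ref{thm:main} has two parts. First, we cut a finite cover of $M$ along disjoint totally geodesic hypersurfaces, and show that the fundamental groups of the pieces map to $\BZ^2$ with finitely generated kernel. The maps are intersection numbers with further totally geodesic hypersurfaces, which we call walls. It is here that $n\ge4$ is needed, since a hyperbolic $3$-manifold with nonempty geodesic boundary has positive first $\ell^2$-Betti number. Second, we change the weights of the walls so that the maps on adjacent pieces differ by matrices in $\SL_2\BQ$, in the spirit of bending \cite{JM}. This produces actions on the finite planes $(\BZ/m)^2$. Each piece acts by translations, which bounds the rank of a point stabilizer. The whole group acts with non-amenable linear part, so the Schreier graphs expand for the same reason as those of Margulis \cite{Margulis}.

\medskip

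The rank of a closed hyperbolic manifold must tend to infinity with its injectivity radius, see \cite{KW}. We also show that for $n\ge4$ it can do so arbitrarily slowly in terms of the volume, even in the presence of a spectral gap.

\begin{sat}\label{thm:slow}
Let $M$ be as in Theorem \ref{thm:main}. There is $\delta>0$ such that for every function $f:\BR_+\to\BR_+$ tending to infinity, $M$ has finite covers $M_i$ with
$$\inj(M_i)\to\infty,\qquad\lambda_1(M_i)\ge\delta,\qquad\rank(\pi_1M_i)\le f(\vol M_i).$$
\end{sat}

The paper is organized as follows. Section \ref{sec:walls} introduces the walls, and Section \ref{sec:acyclic} shows that certain subgroups defined by them have no first $\ell^2$-homology. The maps to $\BZ^2$ are constructed in Section \ref{sec:fiber}. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and Theorem \ref{thm:slow} in Section \ref{sec:slow}. Section \ref{sec:fiber} relies on a variant of Kielak's theorem in which the fibered class is a combination of walls; its proof is given in an appendix.

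\section{Walls}\label{sec:walls}

From now on, $n\ge4$ and $M=\Gamma\backslash\BH^n$ is a closed arithmetic manifold of simplest type. We are free to replace $\Gamma$ by a subgroup of finite index. The first part of the following is due to Bergeron--Haglund--Wise \cite{BHW}. They also prove that quasiconvex subgroups of $\Gamma$ are separable, and the second part then follows from Minasyan \cite{Minasyan}.

\begin{fact}\label{fact:sep}
\begin{enumerate}
\item A finite index subgroup of $\Gamma$ embeds in a right-angled Artin group.
\item Suppose that $Y\subset\Gamma$ is a finite union of sets $g_0G_1g_1\cdots G_rg_r$, where $g_i\in\Gamma$ and the $G_i$ are quasiconvex subgroups. If $1\notin Y$, then $Y$ is disjoint from a finite index normal subgroup.
\end{enumerate}
\end{fact}

We assume that $\Gamma$ itself embeds in a right-angled Artin group and that $M$ is orientable.

Call a hyperplane \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on it. The hyperplanes defined over the field of the quadratic form are closed, so closed hyperplanes are dense. For a unit tangent vector, consider the two hyperplanes perpendicular to its geodesic at distance $1$ from its base point. Some closed hyperplane lies strictly between them, and the same one works for all nearby vectors. As $M$ is compact, finitely many $\Gamma$-orbits of closed hyperplanes suffice for all vectors. We fix such orbits and call their members \emph{walls}. The walls form a locally finite family, and:
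\begin{itemize}
\item two points, or two walls, at distance at least $2$ are separated by a wall;
\item every point of $\D\BH^n$ is a limit of walls;
\item for each $R$, the pairs of walls at distance at most $R$ lie in finitely many orbits.
\end{itemize}
In particular, the angles at which walls cross are bounded below by some $\theta>0$. Fix $L\ge2$ so that no closed geodesic polygon in $\BH^n$ has all sides of length at least $L$ and all angles at least $\theta$. The walls and the constant $L$ remain unchanged when we pass to a finite index subgroup.

The first two conditions below are versions of Haglund and Wise's conditions for a special cube complex.

\begin{lem}\label{lem:setup}
After replacing $\Gamma$ by a finite index subgroup, the following hold.
\begin{itemize}
\item[(a)] If $W$ is a wall, $\gamma\in\Gamma$ and $d(W,\gamma W)\le L$, then $\gamma$ preserves $W$ and each of its sides.
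\item[(b)] If $W,U$ are disjoint walls that no wall separates, then every $\Gamma$-translate of $U$ is disjoint from $W$.
\item[(c)] There are walls $H_1,H_2,H_3$ such that for $i\ne j$ and $\gamma\in\Gamma$, we have $d(H_i,\gamma H_j)>L$ and no wall meets both $H_i$ and $\gamma H_j$.
\item[(d)] The projections of $H_1,H_2,H_3$ to $M$ have connected complement.
\end{itemize}
\end{lem}

\begin{proof}
Up to $\Gamma$, there are finitely many $W$ in (a) and finitely many pairs in (b). For each of them, the elements $\gamma$ that violate the conclusion form a finite union of double cosets of side-preserving wall stabilizers, and $1$ is not among them. So (a) and (b) hold in a finite index normal subgroup.

Let $H$ be a wall and let $\xi\in\D\BH^n$ lie on the boundary of no wall. We claim that if walls $W_j$ converge to $\xi$, then for large $j$ no wall meets both $H$ and $W_j$. Indeed, all segments from $H$ to points near $\xi$ meet a fixed compact set. Were the claim false, a single wall would meet infinitely many $W_j$, and its boundary would contain $\xi$. We can thus choose $H_1,H_2,H_3$ in turn so that (c) holds for $\gamma=1$. The $\gamma$ for which it fails form a finite union of sets $\Stab(H_i)\,g\Stab(H_j)$ and $\Stab(H_i)\Stab(V)\,g\Stab(H_j)$, with $V$ a wall. So Fact \ref{fact:sep} gives (c).

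Finally, every component of $\BH^n\setminus\Gamma H_i$ has infinitely many boundary walls, since it lies within bounded distance of its boundary. By Fact \ref{fact:sep} there is a finite cover in which, for each $i$, the graph dual to the preimage of the projection of $H_i$ has valence at least $6$ everywhere. Such a graph has first Betti number at least $3$. The components of this preimage therefore span a subspace of dimension at least $3$ in cohomology, and we can choose one component for each $i$ so that the three classes are independent. Their complement is connected, and we rename their lifts $H_1,H_2,H_3$.
\end{proof}

We fix $\Gamma$ as in the lemma and co-orient the walls $\Gamma$-invariantly. Set $\CH=\Gamma H_1\cup\Gamma H_2\cup\Gamma H_3$, and call the components of the complement of these walls \emph{pieces}. By (d), $\Gamma$ permutes the pieces transitively.

Let $\Gamma'<\Gamma$ have finite index. A wall $W$ determines a \emph{wall class} $[W]:\Gamma'\to\BZ$, whose value on $\gamma$ is the signed number of walls of $\Gamma'W$ crossed by a path from a generic point $x$ to $\gamma x$. It vanishes on any element that preserves a connected set disjoint from $\Gamma'W$. A \emph{wall character} of $\Gamma'$ is a real linear combination of wall classes, and it is \emph{integral} if the coefficients are integers. Wall characters restrict to wall characters on subgroups of finite index.

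The next lemma says that wall classes alone witness Agol's RFRS condition \cite{Agol}.

\begin{lem}\label{lem:tower}
Let $\Gamma_0<\Gamma$ have finite index, and let $\Gamma_{i+1}$ consist of the elements of $\Gamma_i$ on which every wall class of $\Gamma_i$ is even. Then the $\Gamma_i$ are finite index normal subgroups of $\Gamma_0$ and $\bigcap_i\Gamma_i=1$.
\end{lem}

\begin{proof}
Only the last claim needs proof. Given $g\ne1$, choose a point $x$ on no wall with $d(x,gx)\ge2$. Let $\CS$ be the finite nonempty set of walls separating $x$ from $gx$.

Suppose that two distinct walls $W,W'\in\CS$ are $\Gamma_i$-equivalent, and choose them to be separated by as few walls as possible. By Lemma \ref{lem:setup} (a), some wall separates them, and all such walls lie in $\CS$. Among these, pick $U$ so that no wall separates $W$ from $U$. By (b), every translate of $U$ misses $W$ and $W'$. By minimality, no other wall of $\Gamma_iU$ separates $W$ from $W'$. Hence $[U](\gamma)=\pm1$ for each $\gamma\in\Gamma_i$ with $\gamma W=W'$, so $W$ and $W'$ are not $\Gamma_{i+1}$-equivalent.

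It follows that for large $i$ the walls in $\CS$ are pairwise $\Gamma_i$-inequivalent. If then $g\in\Gamma_i$, we have $[W](g)=\pm1$ for $W\in\CS$, and $g\notin\Gamma_{i+1}$.
\end{proof}

\section{Acyclic subgroups}\label{sec:acyclic}

As $\Gamma$ embeds in a right-angled Artin group, it satisfies the Atiyah conjecture over $\BQ$ by \cite{LOS}. Its Linnell ring $\CD=\CD(\Gamma)$ is therefore a division ring containing $\BQ\Gamma$. For $G<\Gamma$, we write $\CD(G)$ for the division subring generated by $G$. The following can be found in \cite[Chapter 10]{Luck}; see also \cite{Kielak}.

\begin{fact}\label{fact:D}
Let $K\lhd G<\Gamma$.
\begin{enumerate}
\item Coset representatives of $K$ in $G$ are linearly independent over $\CD(K)$, so $\CD(K)$ and $G$ generate a crossed product $\CD(K)*(G/K)$.
\item If $G/K$ is finite, this crossed product is $\CD(G)$. If $G/K\cong\BZ^r$, it is a Noetherian domain whose Ore field of fractions is $\CD(G)$.
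\item The first $\ell^2$-Betti number of $G$ is the dimension of $H_1(G;\CD)$, and equally that of $H_1(G;\CD(G))$.
\end{enumerate}
\end{fact}

Note that $H_0(G;\CD)=0$ whenever $G\neq1$. For brevity, we call $G<\Gamma$ \emph{acyclic} if $G\ne1$ and $H_1(G;\CD)=0$. Examples are infinite cyclic groups, fundamental groups of closed hyperbolic manifolds of dimension at least $3$ \cite{Dodziuk}, and fundamental groups of closed orientable aspherical $3$-manifolds, by \cite{LL} and geometrization. The Mayer--Vietoris sequence of a possibly infinite graph of groups gives two rules.
\begin{itemize}
\item[(i)] If the vertex groups are acyclic and the edge groups are nontrivial, then the whole group is acyclic.
\item[(ii)] If the whole group and the edge groups are acyclic, then so are the vertex groups.
\end{itemize}

\begin{prop}\label{prop:corners}
Let $\Gamma'<\Gamma$ have finite index, let $V$ be a wall, and let $C$ be a component of the complement of the walls in $\CH\cup\Gamma'V$. Then $\Stab_{\Gamma'}(C)$ is acyclic. In particular, the stabilizer of a piece is acyclic.
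\end{prop}

\begin{proof}
Within each of the families $\CH$ and $\Gamma'V\setminus\CH$, distinct walls are at distance more than $L$. So no three of our walls meet. We claim that there is no cycle $W_1,\dots,W_r$ of distinct walls from these families, with $r\geq 3$, in which consecutive walls cross. Given one, choose $p_i\in W_i\cap W_{i+1}$ to minimize the length of the closed polygon $p_1\cdots p_r$. The minimum exists, and each side is longer than $L$, because $W_{i-1}$ and $W_{i+1}$ are distinct walls of the same family. By minimality, the unit vectors along the two sides at $p_i$ have opposite components tangent to $W_i\cap W_{i+1}$. Their normal components make an angle at least $\theta$, and hence so do the vectors themselves. This contradicts the choice of $L$.

Each component of $\D C$ is therefore a tree of convex facets glued along totally geodesic subspaces, and is contractible. So each boundary component $B$ of the compact manifold $Q=\Stab_{\Gamma'}(C)\backslash\bar C$ is a closed orientable aspherical $(n-1)$-manifold whose fundamental group injects into $\Gamma'$.

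The group $\pi_1B$ is acyclic. For $n=4$, this was noted above. For $n\ge5$, each facet of $Q$ is a component of a closed hyperbolic $(n-1)$-manifold cut along closed totally geodesic submanifolds of dimension $n-2\ge3$. Its fundamental group is acyclic by (ii), and then $\pi_1B$ is acyclic by (i).

After shrinking $Q$ slightly, we may regard it as a submanifold of $M'=\Gamma'\backslash\BH^n$. Since $H_1(\D Q;\CD)=0$, Mayer--Vietoris shows that $H_1(Q;\CD)$ injects into $H_1(M';\CD)=0$. The last claim is the case $V\in\CH$.
\end{proof}

The next lemma is a simple instance of the dimension theory of modules over crossed products, as in \cite{BG}.

\begin{lem}\label{lem:subspace}
If $G<\Gamma$ is finitely generated and acyclic, then the homomorphisms $G\to\BQ$ with acyclic kernel form a vector space.
\end{lem}

\begin{proof}
It suffices to take linearly independent $\alpha_1,\alpha_2$ with acyclic kernels $N_1,N_2$ and to show that the kernel of any nonzero combination of them is acyclic. Put $K=N_1\cap N_2$, so that $G/K\cong\BZ^2$, and let $R=\CD(K)*(G/K)$. As $R$ is Noetherian, $E=H_1(G;R)$ is a finitely generated left $R$-module.

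Let $N$ be the kernel of a nonzero combination. Then $R_N=\CD(K)*(N/K)$ is a skew Laurent polynomial ring in one variable. Since $R=R_N\otimes_{\BQ N}\BQ G$ and $\CD(N)$ is flat over $R_N$,
$$H_1(N;\CD(N))=\CD(N)\otimes_{R_N}E.$$
So $N$ is acyclic if and only if $E$ is a torsion $R_N$-module.

Let $x_i\in G$ generate $N_i/K$, and take $e\in E$. The module $Re$ is spanned over $\CD(K)$ by the elements $\gamma e$, where $\gamma$ runs over representatives of $G/K$. By assumption, $e$ is killed by a nonzero polynomial in $x_i$, of degree $d_i$ say. Multiplying on the left by $\gamma$ gives a linear relation among $\gamma e,\gamma x_ie,\dots,\gamma x_i^{d_i}e$ whose first and last coefficients are nonzero. Using these relations for $i=1,2$, we see that $Re$ is spanned by one $d_1\times d_2$ box in each of the finitely many cosets of $\langle x_1,x_2\rangle$ in $G/K$. Thus $E$ is finite dimensional over $\CD(K)$. As $R_N$ is infinite dimensional, $E$ is a torsion $R_N$-module.
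\end{proof}

\begin{kor}\label{kor:null}
Let $\alpha$ be an integral wall character of a finite index subgroup $\Gamma'<\Gamma$, and let $C$ be a piece. Then the kernel of $\alpha$ on $\Stab_{\Gamma'}(C)$ is acyclic.
\end{kor}

\begin{proof}
By Lemma \ref{lem:subspace}, we may assume that $\alpha=[V]$. The walls of $\Gamma'V$ that meet $C$ cut it up in the pattern of a tree, on which $\Stab_{\Gamma'}(C)$ acts. The vertex stabilizers are acyclic by Proposition \ref{prop:corners}. The edge stabilizers are nontrivial, as each contains the fundamental group of a closed hyperbolic manifold of dimension at least $n-2$. All these stabilizers lie in $\ker[V]$, so (i) applies to the action of the kernel.
\end{proof}

\section{Fibering the pieces over $\BZ^2$}\label{sec:fiber}

A finitely generated group $G$ has a Bieri--Neumann--Strebel invariant $\Sigma(G)$, which we view as a cone of nonzero characters $G\to\BR$. We need the following from \cite{BNS}.

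\begin{fact}\label{fact:BNS}
The set $\Sigma(G)$ is open. A homomorphism $c:G\to\BQ^r$ whose image has rank $r$ has finitely generated kernel if and only if $\lambda\circ c\in\Sigma(G)$ for every nonzero linear form $\lambda$ on $\BR^r$. In particular, if $c$ has rank $r$ and finitely generated kernel, then so do all nearby homomorphisms $G\to\BQ^r$.
\end{fact}

Here is the variant of Kielak's theorem that is proved in the appendix.

\begin{prop}\label{prop:kielak}
Let $\Gamma_0<\Gamma$ have finite index, and let $G_1,\dots,G_r<\Gamma_0$ be finitely generated and acyclic. There are a finite index normal subgroup $\Gamma'\lhd\Gamma_0$ and an integral wall character $\psi$ of $\Gamma'$ such that for all $j$ and all $\gamma\in\Gamma_0$, the restriction of $\psi$ to $\Gamma'\cap\gamma G_j\gamma^{-1}$ is nonzero and has finitely generated kernel.
\end{prop}

Because $\psi$ is a wall character, Corollary \ref{kor:null} allows us to fiber its kernel a second time.

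\begin{prop}\label{prop:Z2}
There are a finite index subgroup $\Gamma'<\Gamma$ and a pair $c=(\alpha,\beta):\Gamma'\to\BZ^2$ of integral wall characters such that
\begin{enumerate}
\item $c$ has finitely generated kernel on $\Stab_{\Gamma'}(C)$ for every piece $C$,
\item $c(\Stab_{\Gamma'}(H))$ has finite index in $\BZ^2$ for every $H\in\CH$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:kielak} to the stabilizers in $\Gamma$ of a piece and of $H_1,H_2,H_3$. We obtain a finite index subgroup $\Gamma^\circ$ and an integral wall character $\alpha$. For every piece $C$, the kernel $N_C$ of $\alpha$ on $\Stab_{\Gamma^\circ}(C)$ is finitely generated, and it is acyclic by Corollary \ref{kor:null}. For every $H\in\CH$, the character $\alpha$ is nonzero on $\Stab_{\Gamma^\circ}(H)$; choose an infinite cyclic subgroup $Z_H$ of its kernel there.

Now apply Proposition \ref{prop:kielak} inside $\Gamma^\circ$ to the groups $N_C$ and $Z_H$, taking one $C$ and one $H$ from each $\Gamma^\circ$-orbit. This gives $\Gamma'$ and $\beta$. The kernel of $c$ on $\Stab_{\Gamma'}(C)$ is the kernel of $\beta$ on $\Gamma'\cap N_C$, which proves (1). On $\Stab_{\Gamma'}(H)$, the character $\alpha$ is nonzero, and $\beta$ is nonzero on its kernel. This proves (2).
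\end{proof}

\section{Expanding covers with bounded rank}\label{sec:main}

We now twist the homomorphism $c$ along $\CH$. As in Proposition \ref{prop:Z2}, write $c=\sum v_V[V]$, where $V$ runs over the $\Gamma'$-orbits of walls and $v_V\in\BZ^2$. For $i=2,3$, let $c_i$ be the sum of the terms for which $V$ meets a wall of $\Gamma H_i$, and let $c_1$ be the sum of the remaining terms. By Lemma \ref{lem:setup} (c), we have $c=c_1+c_2+c_3$, and $c_j$ vanishes on $\Stab_{\Gamma'}(H)$ when $H\in\Gamma H_i$ and $j\ne i$. Given an integer $q\geq 1$, set
$$g_1=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad g_2=\begin{pmatrix}1&1/q\\0&1\end{pmatrix},\qquad g_3=\begin{pmatrix}1&0\\1/q&1\end{pmatrix}$$
and $c^*=g_1c_1+g_2c_2+g_3c_3$. Then
\begin{equation}\label{eq:match}
c^*=g_i\,c\quad\text{on }\Stab_{\Gamma'}(H)\text{ for }H\in\Gamma H_i.
\end{equation}
As $q\to\infty$ we have $c^*\to c$. By Fact \ref{fact:BNS}, we may fix $q$ so that $c^*$ also has finitely generated kernel on the stabilizer in $\Gamma'$ of every piece.

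The pieces are the vertices of a tree $T$ with edge set $\CH$. Color them black and white so that neighbors differ, and let $\Lambda<\Gamma'$ be the subgroup of index at most $2$ that preserves the colors. It contains the stabilizers in $\Gamma'$ of all vertices and edges of $T$. Write $c_C$ for the restriction to $\Stab_\Lambda(C)$ of $c$ if $C$ is black, and of $c^*$ if $C$ is white.

\begin{lem}\label{lem:affine}
There are a homomorphism
$$\Phi:\Lambda\to\BZ[1/q]^2\rtimes\SL_2(\BZ[1/q])$$
and a positive multiple $a$ of $q$ with the following properties.
\begin{enumerate}
\item For every piece $C$, the group $\Stab_\Lambda(C)$ acts by translations, and $\Phi$ has finitely generated kernel on it.
\item If $m$ is prime to $a$, then $\Stab_\Lambda(H)$ acts transitively on $(\BZ/m)^2$ for every $H\in\CH$.
\item The image of $\Phi$ contains the translations $a\BZ^2$, and it contains affine maps with linear parts
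$u=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and
$u'=\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a black piece $C_0$. Since $T$ is a tree, we can assign matrices $\ell(C)$ to the pieces so that $\ell(C_0)=1$ and
$$\ell(C')=\ell(C)g_i^{-1}$$
whenever a wall of $\Gamma H_i$ has the black piece $C$ on one side and the white piece $C'$ on the other. If $\gamma\in\Gamma$ preserves the colors, then $\ell(\gamma C)=\rho(\gamma)\ell(C)$ for all $C$, where $\rho(\gamma)=\ell(\gamma C_0)$. So $\rho$ is a homomorphism on the color preserving subgroup of $\Gamma$.

Let $\gamma\in\Stab_\Lambda(C)$ act as the translation by $\tau_C(\gamma)=\ell(C)c_C(\gamma)$. By \eqref{eq:match}, the maps $\tau_C$ and $\tau_{C'}$ of adjacent pieces agree on the stabilizer of the wall between them. Moreover,
$$\tau_{\eta C}(\eta\gamma\eta^{-1})=\rho(\eta)\tau_C(\gamma)\qquad\text{for }\eta\in\Lambda.$$
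So if we send each stable letter $t$ in a Bass--Serre presentation of $\Lambda$ to the linear map $\rho(t)$, all the relations are satisfied. The resulting homomorphism $\Phi$ has linear part $\rho$ and restricts to $\tau_C$ on $\Stab_\Lambda(C)$ for every $C$. This gives (1).

Each $H\in\CH$ bounds a black piece $C$, and $\Stab_\Lambda(H)$ acts by the translations in $\ell(C)c(\Stab_\Lambda(H))$. So (2) holds once $a$ is divisible by $q$ and by the finitely many indices in Proposition \ref{prop:Z2} (2). Taking $C=C_0$ shows that the image contains $a\BZ^2$.

As $\Gamma$ is transitive on pieces, each piece has boundary walls in all three orbits $\Gamma H_i$. Leave $C_0$ through a translate of $H_1$, and then cross a translate of $H_j$, where $j=2$ or $3$. We arrive at a black piece $\gamma C_0$, where $\gamma\in\Gamma$ preserves the colors and $\rho(\gamma)=g_j$. A power of $\gamma$ lies in $\Lambda$. Hence $u,u'\in\rho(\Lambda)$ if $a$ is sufficiently divisible.
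\end{proof}

For $m$ prime to $a$, let $\Lambda_m<\Lambda$ be the stabilizer of $0\in(\BZ/m)^2$. It has index $m^2$.

\begin{lem}\label{lem:rank}
The rank of $\Lambda_m$ is bounded independently of $m$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:affine} (2), we have $\Lambda=\Lambda_m\Stab_\Lambda(H)$ for every $H\in\CH$. So $\Lambda_m\backslash T$ is the finite graph $\Lambda\backslash T$. By (1), the stabilizer of $C$ in $\Lambda_m$ is an extension of a subgroup of $\BZ^2$ by the finitely generated group $\ker c_C$. Thus $\rank(\Lambda_m)$ is at most the number of edges of $\Lambda\backslash T$ plus the sum of $\rank(\ker c_C)+2$ over its vertices.
\end{proof}

Say that a family of finite $\Lambda$-sets $\Omega$ \emph{expands} if there is no sequence of unit vectors $f_j$, each in one of the spaces $\ell^2_0(\Omega)$ of functions with mean zero, such that $\|\gamma f_j-f_j\|\to0$ for all $\gamma\in\Lambda$. By Brooks \cite{Brooks}, a family of finite covers of the closed manifold $\Lambda\backslash\BH^n$ has $\lambda_1$ bounded away from zero if the corresponding coset spaces expand. The proof of the next lemma is Burger's argument \cite{Burger}.

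\begin{lem}\label{lem:expand}
The $\Lambda$-sets $(\BZ/m)^2$, with $m$ prime to $a$, expand.
\end{lem}

\begin{proof}
Suppose that $(f_j)$ is a sequence as above. Let $\mu_j$ be the spectral measure of $f_j$ for the translation group $a\BZ^2$, a probability measure on the dual torus. It has no atom at $0$, because $a\BZ^2$ acts transitively. Since $f_j$ is almost invariant under $a\BZ^2$, the measures $\mu_j$ converge weakly to the Dirac mass at $0$. Since $f_j$ is almost invariant under affine maps with linear parts $u$ and $u'$, the total variation distance between $\mu_j$ and its image under the transpose of $u$ or $u'$ tends to zero.

Identify a neighborhood of $0$ in the torus with one in $\BR^2$, restrict $\mu_j$ to it, and push forward to the projective line. Any weak limit is a probability measure that is invariant under both transposes. But the only invariant probability measure of a nontrivial unipotent matrix is the Dirac mass at its fixed point, and the two fixed points differ.
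\end{proof}

We can now prove the main theorem.

\begin{named}{Theorem \ref{thm:main}}
Every closed arithmetic hyperbolic $n$-manifold of simplest type, with $n\ge4$, has a tower of finite covers $M_i$ with $\vol(M_i)\to\infty$, with $\rank(\pi_1M_i)$ bounded above, and with $\lambda_1(M_i)$ bounded away from zero.
\end{named}

\begin{proof}
Choose a prime $p$ that does not divide $a$, and let $M_i=\Lambda_{p^i}\backslash\BH^n$. These manifolds form a tower, and $M_i$ has degree $p^{2i}$ over $\Lambda\backslash\BH^n$. The two bounds follow from Lemmas \ref{lem:rank} and \ref{lem:expand}.
\end{proof}

\section{Covers with large injectivity radius}\label{sec:slow}

To prove Theorem \ref{thm:slow}, we intersect the groups $\Lambda_m$ with congruence subgroups of much smaller index. By passing to a finite index subgroup at the start, we may assume that $\Gamma<\mathbf G(\BZ)$, where $\mathbf G$ is the restriction of scalars to $\BQ$ of the spin group of the quadratic form. This group is simply connected and almost $\BQ$-simple, and $\Gamma$ is Zariski dense in it. We use the following theorems of Weisfeiler \cite{Weisfeiler} and Salehi Golsefidy--Varj\'u \cite{SGV}.

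\begin{fact}\label{fact:super}
If $\Delta<\mathbf G(\BZ)$ is finitely generated and Zariski dense, then $\Delta$ maps onto $\mathbf G(\BF_p)$ for all large primes $p$, and these $\Delta$-sets expand.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
The kernel of $\Phi$ is an infinite normal subgroup of $\Lambda$, as it contains the commutator subgroup of the stabilizer of a piece. It is therefore Zariski dense in $\mathbf G$, and contains a finitely generated Zariski dense subgroup $\Delta$. For $m$ prime to $a$ and $p$ a large prime, consider the $\Lambda$-set
$$\Omega_{m,p}=(\BZ/m)^2\times\mathbf G(\BF_p).$$
It is transitive, since $\Delta$ acts trivially on the first factor and transitively on the second.

The sets $\Omega_{m,p}$ expand. Indeed, by Fact \ref{fact:super}, unit vectors in $\ell^2_0(\Omega_{m,p})$ that are almost invariant under $\Delta$ are close to their averages over the second factor. These averages lie in $\ell^2_0((\BZ/m)^2)$, and by Lemma \ref{lem:expand} they cannot be almost invariant under $\Lambda$.

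Let $M_{m,p}$ be the cover given by the stabilizer of $(0,1)$. We have shown that $\lambda_1(M_{m,p})$ is bounded away from zero. As $M_{m,p}$ covers the principal congruence cover of level $p$, its injectivity radius tends to infinity with $p$. Finally, $\pi_1M_{m,p}$ has index $|\mathbf G(\BF_p)|$ in $\Lambda_m$, so by Lemma \ref{lem:rank} its rank is bounded in terms of $p$ alone. For each $p$ we may thus choose $m$ so large that $\rank(\pi_1M_{m,p})\le f(\vol M_{m,p})$.
\end{proof}

\section{Appendix}

It remains to prove Proposition \ref{prop:kielak}. Kielak's theorem \cite{Kielak} gives a fibered class on a finite index subgroup, but not one that is known to be a wall character. We follow his strategy, which is to expand elements of the Linnell ring as series along an RFRS tower; Okun and Schreve \cite{OS} have given another account of it. Since the statement we need does not follow formally from his, we include a complete proof.

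For a character $\psi:G\to\BR$, the \emph{Novikov ring} $\Nov(G,\psi)$ consists of the formal sums $\sum a_gg$, with $a_g\in\BQ$, that have finitely many nonzero terms in each set $\{\psi\le t\}$. We use Sikorav's criterion with rational coefficients, see \cite{Kielak,Fisher}.

\begin{fact}\label{fact:sikorav}
Let $G$ be finitely generated and $\psi\ne0$. If $H_1(G;\Nov(G,\psi))$ and $H_1(G;\Nov(G,-\psi))$ vanish, then $\pm\psi\in\Sigma(G)$.
\end{fact}

Let $(\Gamma_i)$ be the tower of Lemma \ref{lem:tower}. Choose a wall character $\chi_i$ of $\Gamma_i$ whose coefficients are linearly independent over $\BQ$. Its kernel is the common kernel of all wall classes, so it is normal in $\Gamma_0$ and contained in $\Gamma_{i+1}$. Let $\CX_i$ be the finite set of $\Gamma_0$-conjugates of $\pm\chi_i$, and set
$$N_0=\Gamma_0,\qquad N_{i+1}=N_i\cap\ker\chi_i.$$
Then $N_i<\Gamma_i$ is normal in $\Gamma_0$, and every $\chi\in\CX_i$ embeds $N_i/N_{i+1}$ in $\BR$ as a finitely generated subgroup. Below, \emph{invariant} means invariant under conjugation by $\Gamma_0$.

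Fix $\chi\in\CX_i$. Call $yg$, where $y\in\CD(N_{i+1})$ and $g\in N_i$, a \emph{homogeneous} element with \emph{coefficient} $y$ and \emph{degree} $\chi(g)$. By Fact \ref{fact:D}, every $x\in\CD(N_i)$ is a quotient of two finite sums of homogeneous elements. Factoring out the lowest term of the denominator, we can write
\begin{equation}\label{eq:ore}
x=p(1-u)^{-1},
\end{equation}
where $p,u$ are such sums and all terms of $u$ have positive degree. Collecting terms in $\sum_kpu^k$ gives the \emph{$\chi$-expansion} of $x$. This is the usual embedding of $\CD(N_i)$ in the division ring of series of homogeneous elements whose degrees tend to infinity.

We first show that after finitely many rounds of expansion, all coefficients are in the group ring. For $S\subset\CD(N_i)$, let $\langle S\rangle$ be the smallest invariant subring containing $S$ and $\BQ N_i$. Define $R_i^s\subset\CD(N_i)$, for $i\le s$, by downward induction on $i$. We set $R_s^s=\BQ N_s$, and we let $x\in R_i^s$ if there is a finite set $S\subset R_{i+1}^s$ such that for every $\chi\in\CX_i$, all coefficients of the $\chi$-expansion of $x$ lie in $\langle S\rangle$. By induction, $R_i^s$ is an invariant subring containing $\BQ N_i$, and $R_i^s\subset R_i^{s+1}$.

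\begin{lem}\label{lem:depth}
We have $\CD(\Gamma_0)=\bigcup_sR_0^s$.
\end{lem}

\begin{proof}
The following observation drives the proof.
\begin{itemize}
\item[($*$)] Let $0\ne x\in R_i^s$, where $i<s$. Suppose that for each $\chi\in\CX_i$, the lowest coefficient $y_\chi$ of the $\chi$-expansion of $x$ has its inverse in $R_{i+1}^s$. Then $x^{-1}\in R_i^s$.
\end{itemize}
Indeed, factor out the lowest term and sum the geometric series. If $S$ is a finite set for $x$ as in the definition, then $S$ together with the $y_\chi^{-1}$ is one for $x^{-1}$.

Suppose that $0\ne x\in\BQ N_i$ and that the elements of its support lie in distinct cosets of $N_s$, where $s\ge i$. We claim that $x^{-1}\in R_i^s$. If $i=s$, then $x$ is a monomial and this is clear. If $i<s$, each $y_\chi\in\BQ N_{i+1}$ has the same property as $x$, so the claim follows from ($*$) by downward induction on $i$. As $\bigcap_sN_s=1$, every nonzero element of $\BQ N_i$ has its inverse in some $R_i^s$.

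This starts a second downward induction on $i$, for fixed $s$. By ($*$) and the finiteness of $\CX_i$, every nonzero element of $R_i^s$ has its inverse in $R_i^{s'}$ for some $s'\geq s$. So $\bigcup_sR_0^s$ is a division subring of $\CD(\Gamma_0)$ that contains $\Gamma_0$, and is therefore all of it.
\end{proof}

Next, we replace the iterated expansion by a single one. Fix $s$ and put $N_i'=N_i\cap\Gamma_s$. A character $\psi$ of $\Gamma_s$ defines a valuation $v_\psi$ on $\CD(\Gamma_s)$: it is the lowest degree on the crossed product $\CD(\ker\psi)*\psi(\Gamma_s)$, extended to fractions. For $N<\Gamma_s$, the same construction shows that its restriction to $\CD(N)$ depends only on $\psi|_N$. The completion of $\BQ\Gamma_s$ with respect to $v_\psi$ is $\Nov(\Gamma_s,\psi)$.

Given a finite invariant set $\Psi$ of characters of $\Gamma_s$, let $A_i(\Psi)$ consist of the elements of $\CD(N_i')$ that lie in the $v_\psi$-closure of $\BQ N_i'$ for every $\psi\in\Psi$. This is an invariant subring. If $\gamma_1,\dots,\gamma_d$ are coset representatives for $N_i'$ in $N_i$, then
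$$B_i(\Psi)=\bigoplus_jA_i(\Psi)\gamma_j\ \subset\ \bigoplus_j\CD(N_i')\gamma_j=\CD(N_i)$$
is an invariant subring containing $\BQ N_i$.

\begin{lem}\label{lem:approx}
For every finite set $F\subset R_i^s$, there is a nonempty finite invariant set $\Psi=-\Psi$ of wall characters of $\Gamma_s$ such that $F\subset B_i(\Psi)$.
\end{lem}

\begin{proof}
If $i=s$, take $\Psi=\{0\}$. Otherwise, there is a finite $S\subset R_{i+1}^s$ such that all coefficients of the expansions of elements of $F$ lie in $\langle S\rangle$. By downward induction, $\langle S\rangle\subset B_{i+1}(\Psi')$ for some $\Psi'$ as in the statement. We claim that for small $\epsilon>0$, we can take
$$\Psi=\{\chi+\epsilon\varphi\mid\chi\in\CX_i,\ \varphi\in\Psi'\}.$$
Since each $\chi$ vanishes on $N_{i+1}$, we have $v_{\chi+\epsilon\varphi}=\epsilon v_\varphi$ on $\CD(N_{i+1}')$, so $B_{i+1}(\Psi')\subset B_i(\Psi)$. Fix $x\in F$ and $\psi=\chi+\epsilon\varphi$, and let $x_t$ be the sum of the terms of degree at most $t$ in the $\chi$-expansion of $x$. Then $x_t\in B_i(\Psi)$. Extend all the valuations to $\CD(N_i)$ by setting $v(\sum z_j\gamma_j)=\min_jv(z_j)$. It suffices to show that $v_\psi(x-x_t)\to\infty$ as $t\to\infty$.

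In what follows, the positive constants $\kappa,C_1,C_2,C_3$ are independent of $\epsilon$ and $t$. Put $w=\min_{\varphi'\in\Psi'}v_{\varphi'}$. As $\Psi'$ is invariant and there are finitely many products $\gamma_j\gamma_k$, we have
\begin{equation}\label{eq:defect}
w(zz')\ge w(z)+w(z')-C_1\qquad\text{for }z,z'\in\CD(N_i).
\end{equation}
If $z=\sum z_j\gamma_j$ is homogeneous, then each nonzero $z_j$ lies in $\CD(N_{i+1}')h_j$ for some $h_j\in N_i'$ with $\chi(h_j)=\deg z-\chi(\gamma_j)$. Hence $v_\psi(z_j)=\chi(h_j)+\epsilon v_\varphi(z_j)$, and
\begin{equation}\label{eq:homog}
v_\psi(z)\ge\deg z-C_2+\epsilon w(z).
\end{equation}

Write $x$ as in \eqref{eq:ore}, where the terms of $u$ have degree at least $\kappa$. By a \emph{word} of length $k$ we mean the product of a term of $p$ with $k$ terms of $u$. A word $z$ of length $k$ is homogeneous, with $\deg z\ge\kappa k-C_3$, and \eqref{eq:defect} gives $w(z)\ge-C_3(k+1)$ if $C_3$ is large enough. Choose $\epsilon<\kappa/(2C_3)$; one $\epsilon$ will do for the finitely many $x$ and $\chi$. Then \eqref{eq:homog} shows that $v_\psi(z)-\frac12\deg z$ is bounded below over all words $z$.

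The element $x_t$ is the sum of the words of degree at most $t$. Therefore
$$x-x_t=r_t(1-u)^{-1},\qquad\text{where }r_t=p-x_t+x_tu$$
is a finite sum of words of degree greater than $t$. So $v_\psi(r_t)\to\infty$. Right multiplication by $(1-u)^{-1}$ is a linear map of a finite dimensional left $\CD(N_i')$-vector space, so it lowers $v_\psi$ by a bounded amount. Thus $v_\psi(x-x_t)\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kielak}]
Let $G$ be one of the groups $G_j$, and let $P_*$ be a resolution of $\BQ$ by free left $\BQ G$-modules with $P_0,P_1$ finitely generated. The complex $\CD(\Gamma_0)\otimes_{\BQ G}P_*$ of vector spaces is exact in degrees $0$ and $1$. So there are linear maps $h_0,h_1$, of degree one, with
$$\D h_0=\mathrm{id},\qquad \D h_1+h_0\D=\mathrm{id}$$
in these degrees. Their matrices have finitely many nonzero entries. By Lemmas \ref{lem:depth} and \ref{lem:approx}, there are $s$ and $\Psi$ such that these entries lie in $B_0(\Psi)$, for all the $G_j$ at once. Set $\Gamma'=\Gamma_s$ and pick $\psi\in\Psi$.

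By definition of $A=A_0(\Psi)$, the inclusion $\BQ\Gamma'\subset\Nov(\Gamma',\psi)$ extends to a ring homomorphism on $A$, and $B_0(\Psi)=A\otimes_{\BQ\Gamma'}\BQ\Gamma_0$. Tensoring $h_0$ and $h_1$ over $A$ with the Novikov ring gives
$$H_k\big(G;\Nov(\Gamma',\psi)\otimes_{\BQ\Gamma'}\BQ\Gamma_0\big)=0\qquad\text{for }k=0,1.$$
Now decompose $\Gamma_0$ into double cosets $\Gamma'\gamma G$ and apply Shapiro's lemma. We find that $H_k(G';\Nov(\Gamma',\psi))=0$ for $k=0,1$ and every $G'=\Gamma'\cap\gamma G\gamma^{-1}$. As a right $\BQ G'$-module, $\Nov(G',\psi)$ is a direct summand of $\Nov(\Gamma',\psi)$. Hence
$$H_0(G';\Nov(G',\psi))=H_1(G';\Nov(G',\psi))=0,$$
and the same holds for $-\psi\in\Psi$. The vanishing of $H_0$ implies that $\psi$ is nonzero on $G'$, since otherwise the Novikov ring would be $\BQ G'$. By Fact \ref{fact:sikorav}, both $\psi|_{G'}$ and $-\psi|_{G'}$ lie in $\Sigma(G')$.

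The groups $G'$ fall into finitely many $\Gamma'$-conjugacy classes, and each $\Sigma(G')$ is open. We may therefore perturb the coefficients of $\psi$ to be rational, and scale them to be integers. By Fact \ref{fact:BNS}, the resulting integral wall character has finitely generated kernel on every $G'$.
\end{proof}

\end{document}
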